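# Rationality properties of representations of finite reductive groups

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Throughout, $G$ is a connected reductive group over $\mathbf k=\bar F_p$, and $F:G\to G$ is a Steinberg endomorphism (some power of $F$ is a Frobenius map). An irreducible character $\chi$ of $G^F$ determines a simple factor of $\mathbf Q[G^F]$ with centre $\mathbf Q(\chi)$. The class of this factor in $\operatorname{Br}\mathbf Q(\chi)$ is the *Brauer class* of $\chi$, and its order is the Schur index. We write $\mathfrak q$ for the class of the quaternion algebra over $\mathbf Q$ ramified at $p$ and $\infty$, and also for its image over any number field.

For $G$ split, simple and adjoint, Lusztig [L2, 0.2] proved that a unipotent representation with rational character is defined over $\mathbf Q$. We remove the word "unipotent" and allow any character field.

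**Theorem 0.2.** *Let $G$ be simple, adjoint and split over $F_q$.*

*(a) Every irreducible representation of $G^F$ with rational character is defined over $\mathbf Q$.*

*(b) Every irreducible character $\chi$ of $G^F$ is afforded over $\mathbf Q(\chi)$, unless its Jordan correspondent has a factor in the Harish-Chandra series of a cuspidal unipotent character of $E_7$. In that case $\sqrt{-q}\in\mathbf Q(\chi)$ and the Brauer class is $\mathfrak q$.*

**0.3.** We deduce this from a Jordan decomposition of Brauer classes for all $G$. Assume that the centre of $G$ is connected. Fix an $F$-stable Borel pair $T\subset B$, with roots $\Phi\supset\Phi^+$, Weyl group $W$ and length function $l$. Let $N$ be prime to $p$ and divisible by $|T'^F|$ for all $F$-stable maximal tori $T'$. Let $T_N$ be the $N$-torsion of $T$. Let $L$ be a sufficiently large, totally imaginary, finite Galois extension of $\mathbf Q$, and put $\Lambda=\operatorname{Hom}(T_N,L^\times)$.

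For $\mu\in\Lambda$ let $\Phi_\mu$ be the set of roots whose coroot is killed by $\mu$. The stabilizer $W_\mu$ is the Weyl group of $\Phi_\mu$ [DL, 5.13]. Call $x\in W$ *$\mu$-minimal* if $x(\Phi_\mu\cap\Phi^+)\subset\Phi^+$. Each element of $W\mu$ is $x\mu$ for exactly one such $x$.

Fix $\lambda\in\Lambda$ with $\lambda\circ F=w_1\lambda$, where $w_1$ is $\lambda$-minimal. For $w\in W_\lambda$ we have the Deligne–Lusztig character $R^\lambda_{w_1w}$. The constituents of these characters form a Lusztig series $\mathcal E_\lambda$, and every series arises in this way.

Let $H$ be the pinned group with maximal torus $T$ and roots $\Phi_\lambda$, with the pinned Steinberg endomorphism $F$ that acts on $X(T)$ by $w_1^{-1}F^*$. It is dual to the centralizer of the semisimple element attached to $\lambda$. Let $\mathcal U$ be the set of unipotent characters of $H^F$, and let $R_w$ $(w\in W_\lambda)$ be its unipotent Deligne–Lusztig characters.

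Fix a group $\mathcal Z$ of characters of $(G/G_{der})^F$. We regard them as characters of $G^F$ and as invariant elements of $\Lambda$. The group $\mathcal Z\rtimes\operatorname{Gal}(L/\mathbf Q)$ acts on $\Lambda$; let $\Gamma$ be the stabilizer of $W\lambda$. For $\xi=(z,\sigma)\in\Gamma$, let $\gamma_\xi$ be the $\xi\lambda$-minimal element taking $\xi\lambda$ to $\lambda$. It defines a pinned automorphism of $H$ commuting with $F$. So $\Gamma$ acts on $L[G^F]$ and $L[H^F]$ by
$$ag\mapsto\sigma(a)z(g)^{-1}g,\qquad ah\mapsto\sigma(a)\gamma_\xi(h).$$

A semilinear action of a group on $\operatorname{End}_L(U)$ is induced by semilinear maps $U\to U$. Their factor set is a class in the second cohomology group with values in $L^\times$. For $\chi\in\mathcal E_\lambda$ and $\psi\in\mathcal U$, with stabilizers $\Gamma_\chi$ and $\Gamma_\psi$, we thus get
$$[\chi]\in H^2(\Gamma_\chi,L^\times),\qquad[\psi]\in H^2(\Gamma_\psi,L^\times).$$
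If $\mathcal Z=1$, then $[\chi]$ is the Brauer class of $\chi$, up to a sign convention.

Any connected reductive group $G'$ has a regular embedding in a group $G$ as above. Take $\mathcal Z=\operatorname{Irr}(G^F/G'^F)$. By Clifford theory, the part of $\mathbf Q[G'^F]$ lying under $\chi$ is Morita equivalent to the opposite of the crossed product of $L$ and $\Gamma_\chi$ defined by $[\chi]$. So $[\chi]$ determines the fields and Brauer classes of the characters of $G'^F$ under $\chi$.

**Theorem 0.4.** *There is a $\Gamma$-equivariant bijection $\mathcal U\to\mathcal E_\lambda$, $\psi\mapsto\chi_\psi$, such that*

*(a) $\langle\chi_\psi,R^\lambda_{w_1w}\rangle=(-1)^{l(w_1)}\langle\psi,R_w\rangle$ for all $w\in W_\lambda$;*

*(b) $[\chi_\psi]=[\psi]+[\chi_{St}]$ in $H^2(\Gamma_\psi,L^\times)$, where $St$ is the Steinberg character of $H^F$.*

The class $[\chi_{St}]$ is computed in 4.1. In 4.4 we evaluate (b) for all adjoint simple groups with a Frobenius map, and for the unitary groups. We do not tabulate $[\psi]$ in the other cases.

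**Theorem 0.5.** *If $G$ is simple, of any isogeny type, then every irreducible character of $G^F$ has Schur index at most $2$.*

It has been conjectured that this bound holds for all finite quasi-simple groups (see [T3]). With [T1] and the classification of finite simple groups, 0.5 proves the conjecture for all but finitely many groups. The exceptional covers, the Tits group and the covers of sporadic groups are not examined here.

**0.6.** The Schur indices of unipotent characters were determined by Lusztig, Geck and Ohmori (see [L2], [G], [GM, §4.5]). Their extensions by automorphisms were studied by Dudas and Malle [DuM]. We use these results in Sec. 4 and 5.

Beyond the unipotent case, Schur indices were known for $GL_n$ [Z] and $SL_n$ [T2], for regular and semisimple characters ([Oh1], [V]), and for some characters of unitary groups [Oh2]. Gow [Go] obtained the bound $2$ for classical matrix groups. Frobenius–Schur indicators were known in many cases, see [TV]. Galois equivariance of the Jordan decomposition for connected centre is due to Srinivasan and Vinroot [SV].

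Our proof rests on the equivalence of Hecke categories of Lusztig and Yun [LY]. They, and Eteve [E], obtained an $\ell$-adic Jordan decomposition from such an equivalence by taking a twisted centre or trace. We work with motives, as in [SW], so that the coefficients lie in a number field (Sec. 1, 2). We then compare local invariants (Sec. 3). The use of the Hasse principle and of Poincaré duality follows [L2]. The invariants at $p$ come from Frobenius slopes, as in the theory of abelian varieties over finite fields.

## 1. The Hecke category

**1.1.** For a quotient stack $Y$ over $\mathbf k$, let $D(Y)$ be the category of motivic sheaves with coefficients in $L$ ([CD], [RS]). We use the six operations, invariance under universal homeomorphisms, the Künneth formula for direct images [JY], and the $\ell$-adic realization attached to an embedding $L\subset\bar{\mathbf Q}_\ell$, $\ell\ne p$. Direct image along a $T_N$-gerbe means taking invariants. Put
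$$A\{n\}=A(n)[2n],\qquad\operatorname{Hom}^\bullet(A,A')=\bigoplus_n\operatorname{Hom}(A,A'\{n\}).$$
The motivic cohomology of $\mathbf k$ is $L$, in bidegree $(0,0)$. Hence that of $BT$ is $R=\operatorname{Sym}(X(T)\otimes L)$, with $X(T)$ in bidegree $(2,1)$.

Let $\tilde B\to B$ be the pull-back of the $N$-th power map of $T$. Then $\mathcal F=G/\tilde B$ is a $T_N$-gerbe over the flag manifold; let $\nu$ be its dimension. Put $\mathcal Y=G\backslash\mathcal F^2$. We denote inverse images of $A\in D(\mathcal Y)$ by $A(x,y)$, and direct image along the variable $y$ by $\int_y$. Convolution is
$$(A\star A')(x,z)=\int_yA(x,y)\otimes A'(y,z).$$
The action of $T_N\times T_N$ splits $D(\mathcal Y)$ into summands ${}_{\mu'}D_\mu$, and the unit object into summands $1_\mu$.

Put $\mathbb DA=\mathcal Hom(A,L\{\nu\})$ and $A^\vee(x,y)=\mathbb DA(y,x)$. Restricting to $x=z$, pairing, and integrating over $y$ gives $ev:A^\vee\star A\to1$. For the objects considered below, this makes $A^\vee$ a dual of $A$.

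All constructions of Sec. 1 and 2 apply also to $H$, with $N=1$ and $\lambda=1$.

**1.2.** The stratum of $\mathcal Y$ indexed by $w\in W$ carries one local system of rank one for each $\mu\in\Lambda$. Let $\Delta_{w,\mu},\nabla_{w,\mu}\in{}_{w\mu}D_\mu$ be its two extensions. Let $s$ be a simple reflection.

If $s\mu=\mu$, the local system extends to a local system $C_{s,\mu}$ on the closure of the stratum. If $s\mu\ne\mu$, we put $C_{s,\mu}=\Delta_{s,\mu}=\nabla_{s,\mu}$, and then $C_{s,s\mu}\star C_{s,\mu}\cong1_\mu\{-1\}$. These rank one calculations [LY, §3] use only that a non-trivial Kummer sheaf on $\mathbf G_m$ has no cohomology, which is also true for motives.

Let $\mathcal S$ be generated by the $1_\mu$ and the $C_{s,\mu}$ under $\star$, shifts $\{n\}$, direct sums and direct summands.

**Lemma 1.3.** *For $A,A'\in\mathcal S$ we have $\operatorname{Hom}(A,A'(n)[m])=0$ unless $m=2n$. The space $\operatorname{Hom}^\bullet(A,A')\otimes\bar{\mathbf Q}_\ell$ is the space of morphisms of all degrees between the realizations. The same holds for external products of objects of $\mathcal S$, and $\operatorname{Hom}^\bullet$ takes external products to tensor products.*

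Up to shifts $\{n\}$, the object $\Delta_w\star C_s$ is either $\Delta_{ws}$ or an extension of $\Delta_w$ and $\Delta_{ws}$. The same is true for $\nabla$. So $A$ is a summand of an iterated extension of objects $\Delta\{n\}$, and $A'$ is a summand of an iterated extension of objects $\nabla\{n\}$. The morphisms from $\Delta_{w,\mu}$ to the twists and shifts of $\nabla_{w',\mu'}$ form $R$ if $(w,\mu)=(w',\mu')$, and vanish otherwise. The long exact sequences give all the assertions. $\square$

**1.4.** A shift of a product of objects $C_{s,\mu}$ with $s\mu\ne\mu$ is called *minimal*. Minimal objects are invertible. They are the $\Delta_{x,\mu}\{n\}$ with $x$ $\mu$-minimal. The *length* $l(x)-2n$ is additive under $\star$. A minimal object of ${}_{\mu'}D_\mu$ is determined by its length, and its automorphisms are scalars. Conjugation by it acts on $\operatorname{End}^\bullet(1)=R$ by $x$.

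Let $\mathcal C=\mathcal S\cap{}_\lambda D_\lambda$. Each simple reflection $t$ of $W_\lambda$ has the form $xsx^{-1}$, with $s$ simple in $W$ and $x$ minimal for $x^{-1}\lambda$. Put $B_t=\Delta_x\star C_s\star\Delta_x^{-1}$. The $B_t$ generate $\mathcal C$, since the minimal factors in a product can be moved to one side.

Let $\mathcal D$ be the category of Soergel $R$-bimodules for $W_\lambda$, graded so that $X(T)$ has degree $1$. By 1.3 and [LY, Theorem 1.3 and §§7, 9], there is a monoidal equivalence
$$\mathcal D\otimes\bar{\mathbf Q}_\ell\cong\mathcal C\otimes\bar{\mathbf Q}_\ell\tag{a}$$
which is the identity on $R$ and takes $R\otimes_{R^t}R$ to $B_t$. In particular, by 1.3, the isomorphism class of $B_t$ does not depend on $x$, and $\operatorname{Hom}(B_t,1)$ is a line. Choose $\epsilon_t\ne0$ in this line.

**Lemma 1.5.** *(a) There is a unique $L$-linear monoidal equivalence $\mathcal D\to\mathcal C$ which is the identity on $R$ and takes $R\otimes_{R^t}R$, with its multiplication map to $R$, to $(B_t,\epsilon_t)$.*

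*(b) A linear or semilinear monoidal autoequivalence of $\mathcal C$ which permutes the $B_t$ is determined, up to a unique monoidal isomorphism, by its action on $R$.*

*(c) An automorphism of the identity functor of $\mathcal C$, natural for morphisms of all degrees, is a scalar.*

*These statements also hold over $\bar{\mathbf Q}_\ell$.*

By Libedinsky's theorem (see [EW]), the morphisms between products of the bimodules $R\otimes_{R^t}R$ are generated by $R$, the maps $\epsilon_t$, and four further kinds of morphism. Each of these spans the morphisms of its degree, and is normalized as follows.

- The unit $\eta_t:1\to B_t\{1\}$ is normalized by $\epsilon_t\eta_t=\alpha_t$.
- The product and the coproduct of $B_t$ are normalized by the unit and counit axioms.
- The braid morphism $f:B_tB_{t'}\cdots\to B_{t'}B_t\cdots$ is normalized by $(\epsilon_{t'}\epsilon_t\cdots)\circ f\equiv\epsilon_t\epsilon_{t'}\cdots$ modulo $R_{>0}\operatorname{Hom}^\bullet(B_tB_{t'}\cdots,1)$.

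Rescale 1.4(a) so that it takes the multiplication maps to the $\epsilon_t$. The normalizations are equations over $L$ in one-dimensional spaces. So the images of the generators are uniquely determined and lie in $\mathcal C$. This gives (a).

The pair $(B_t,\epsilon_t)$ has no non-trivial automorphisms. So (a) identifies any functor as in (b) with transport of bimodules along its action on $R$. This gives (b).

Finally, an indecomposable object has only scalar automorphisms, and it has a non-zero morphism of some degree to $1$. This gives (c). $\square$

From now on we identify $\mathcal C$, and its analogue for $H$, with $\mathcal D$.

## 2. The trace of Frobenius

**2.1.** The map $\delta:G^F\backslash\mathcal F\to\mathcal Y$, $x\mapsto(x,Fx)$, is smooth by Lang's theorem. Let $\pi:G^F\backslash\mathcal F\to BG^F$ be the projection. Put
$$ch(A)=\pi_*\delta^*A=\int_xA(x,Fx).$$
This is a motive over $\mathbf k$ with an action of $G^F$. If $A\in\mathcal S$, it has weight zero, so it is a Chow motive [Bo].

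The substitution $(x,y)\mapsto(y,Fx)$ is a universal homeomorphism of $\mathcal F^2$. Pulling back along it gives natural isomorphisms, called *rotations*,
$$\rho_{A,C}:ch(A\star C)\to ch(F^*C\star A).$$
The map $\rho_{A,1}$ is the identity, and $\rho_{1,C}$ is pull-back by $F$. Composing substitutions gives
$$\rho_{A,C\star C'}=\rho_{F^*C'\star A,\,C}\circ\rho_{A\star C,\,C'}.\tag{a}$$
For invertible $C$ put
$$j_C=\rho_{A\star C^{-1},C}:ch(A)\to ch(F^*C\star A\star C^{-1}).$$
By (a), we have $j_Cj_{C'}=j_{C\star C'}$, and $j_C$ carries the rotation of $C'$ to the rotation of $C\star C'\star C^{-1}$.

**2.2.** Let $P=\Delta_{w_1,\lambda}$. For $A\in\mathcal D$ put
$$\mathbf t(A)=ch(P\star A),\qquad FA=P^{-1}\star F^*A\star P.$$
The functor $F$ acts on $R$ by $w_1^{-1}F^*$. By 1.5(b) it is the same for $G$ as for $H$. We have rotations $\rho:\mathbf t(A\star C)\to\mathbf t(FC\star A)$. Let $V(A)$ be the $\ell$-adic cohomology of $\mathbf t(A)$. We add a subscript $G$ or $H$ when necessary.

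Form the coend
$$\mathcal T(A,A')=\int^{C\in\mathcal D}\operatorname{Hom}^\bullet(A,FC\star A'\star C^\vee).$$
Elements are composed by convolving the objects $C$, so $\mathcal T$ is a category which depends only on $(\mathcal D,F)$. To $f:A\to FC\star A'\star C^\vee$ attach
$$\Theta(f)=\mathbf t(1\star ev)\circ\rho^{-1}\circ\mathbf t(f):\mathbf t(A)\to\mathbf t(A').$$
By 2.1(a), $\Theta$ is a functor. It takes an element with $C=1$ to $\mathbf t(f)$. It takes the element given by the coevaluation of $C$ to $\rho_{A,C}^{-1}$.

**Proposition 2.3.** *The map $\Theta:\mathcal T(A,A')\to\operatorname{Hom}^\bullet_{G^F}(\mathbf tA,\mathbf tA')$ is bijective. After extending scalars to $\bar{\mathbf Q}_\ell$, both sides are equal to $\operatorname{Hom}_{G^F}(V(A),V(A'))$.*

We absorb $P$ into $A$ and $A'$, and work with $ch$. Let $\mathcal K\subset D(\mathcal Y\times\mathcal Y)$ consist of the summands of direct sums of external products of objects of $\mathcal S$. For $\mathcal M\in D(\mathcal Y\times\mathcal Y)$ put
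$$\Xi(\mathcal M)(x,x')=\int_{y,z}\mathcal M((x,y),(x',z))\otimes A'(y,z),\qquad h(\mathcal M)=\operatorname{Hom}^\bullet(A,\Xi\mathcal M).$$
Then $\Xi(C_1\boxtimes\mathbb DC_2)=C_1\star A'\star C_2^\vee$. By 1.3, the homological functor $h$ vanishes on $\mathcal K[k]$ for $k\ne0$.

Let $J=(1,F)_*L\{\nu\}$, where $(1,F):\mathcal Y\to\mathcal Y\times\mathcal Y$. We need three facts about $J$.

(i) By adjunction,
$$\operatorname{Hom}^\bullet(C_1\boxtimes\mathbb DC_2,J[k])=\operatorname{Hom}^\bullet(C_1,F^*C_2[k]).$$
This is zero for $k\ne0$.

(ii) $J$ lies in the thick subcategory generated by $\mathcal K$. Indeed, its $!$-restriction to a stratum is zero, or is a direct image along a map whose fibre is an extension of a finite abelian group by a connected solvable group. Such a direct image is an iterated extension of twists and shifts of local systems of rank one.

(iii) We have $\Xi(J)=\delta_*\pi^!ch(A')$, and hence $h(J)=\operatorname{Hom}^\bullet_{G^F}(chA,chA')$. Indeed, the map $G\backslash\mathcal F^4\to\mathcal Y^3$ given by $(x,y),(x',z),(y,z)$ is smooth. By Lang's theorem, its base change along $(1,F)\times1$ is $G^F\backslash\mathcal F^2$, mapped to $G\backslash\mathcal F^4$ by $x'=Fx$, $z=Fy$. Now apply the Künneth formula and smooth base change to $J\boxtimes A'$.

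By 1.3 and [Bo], $\mathcal K$ is the heart of a bounded weight structure on the thick subcategory that it generates. By (i) and (ii), $J$ has weights $\ge0$. Two successive weight decompositions give maps $K_1\to K_0\to J$ with $K_i\in\mathcal K$. This sequence becomes right exact under every homological functor that vanishes on $\mathcal K[k]$ for $k>0$. We apply this to $h$ and to $\operatorname{Hom}^\bullet(K,-)$ for $K\in\mathcal K$. Yoneda's lemma gives
$$h(J)=\int^{K\in\mathcal K}h(K)\otimes\operatorname{Hom}^\bullet(K,J)=\int^{C_1,C_2}\operatorname{Hom}^\bullet(A,C_1\star A'\star C_2^\vee)\otimes\operatorname{Hom}^\bullet(C_1,F^*C_2).$$
Only $C_2\in\mathcal C$ contributes. Applying Yoneda's lemma to $C_1$ identifies the last expression with $\mathcal T(A,A')$.

We compare this bijection with $\Theta$. By (i) and (iii), it sends $f:A\to F^*C\star A'\star C^\vee$ to $ch(f)$ followed by a map
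$$\int_{x,y,z}C(Fx,Fy)\otimes A'(y,z)\otimes\mathbb DC(Fx,z)\longrightarrow\int_yA'(y,Fy).$$
This map restricts to $z=Fy$, pairs $C$ with $\mathbb DC$, and integrates over $x$. The map $ch(1\star ev)\circ\rho^{-1}$ does the same, except that it first replaces $Fx$ by a new variable. The two maps differ by the degree of $F$ on $\mathcal F$. So $\Theta$ is bijective.

By 1.3, realization identifies $\bigoplus_n\operatorname{Hom}(A,\Xi\mathcal M(n)[m])\otimes\bar{\mathbf Q}_\ell$ with the $\ell$-adic morphisms of degree $m$, for $\mathcal M\in\mathcal K$. By (ii) the same holds for $\mathcal M=J$. The $n$-th summand gives maps between the cohomologies of two Chow motives which raise degrees by $m$ and Frobenius weights by $2n$. By purity it is zero unless $m=2n$. $\square$

**2.4.** We have obtained isomorphisms
$$\operatorname{Hom}^\bullet_{G^F}(\mathbf t_GA,\mathbf t_GA')\cong\mathcal T(A,A')\cong\operatorname{Hom}^\bullet_{H^F}(\mathbf t_HA,\mathbf t_HA').\tag{a}$$
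They respect composition, the maps $\mathbf t(f)$ and the rotations. Every morphism is a sum of composites of maps $\mathbf t(f)$ and inverse rotations.

Let $A_0$ be the sum of all words in the $B_t$ of length at most $\nu$. Every indecomposable object of $\mathcal D$ is a shift of a summand of $A_0$. The simple factors of $\mathcal T(A_0,A_0)\otimes\bar{\mathbf Q}_\ell$ correspond to the constituents $\chi$ of $V_G(A_0)$, and also to the constituents $\psi$ of $V_H(A_0)$. This defines a bijection $\psi\mapsto\chi_\psi$. Corresponding multiplicity spaces are isomorphic graded $\mathcal T$-modules, up to a shift. Each of them lies in degrees of one parity.

*The shift is $l(w_1)$.* Let $A$ be a word of length $k$. Then $\mathbb D(P\star A)$ is the complex conjugate of $P\star A$, shifted by $\{k+l(w_1)\}$. Characters on the cohomology of a Chow motive commute with conjugation of the coefficients [KM]. So Poincaré duality shows that the multiplicities of $\chi$ in $V_G(A)$ are symmetric about the degree $k+l(w_1)$. For $H$ they are symmetric about $k$. This proves the claim.

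In the Grothendieck group modulo Tate twists, $B_t=\Delta_t+1$ and $\Delta_x\Delta_y=\Delta_{xy}$. So the Euler characteristic of $V_G(A)$ is $\sum R^\lambda_{w_1w}$, and that of $V_H(A)$ is $\sum R_w$. In both sums $w$ runs over the products of the subwords of $A$. Induction on the length of $w$ gives 0.4(a). The constituents of $V_H(A_0)$ are exactly the unipotent characters. It follows that those of $V_G(A_0)$ form $\mathcal E_\lambda$.

## 3. Local invariants

**3.1.** Let $\xi=(z,\sigma)\in\Gamma$. The character $z$ defines a local system $\mathcal L_z$ of rank one on $\mathcal Y$, coming from the torus $G/G_{der}$. It satisfies
$$\mathcal L_z(x,y)\otimes\mathcal L_z(y,x')=\mathcal L_z(x,x'),\qquad F^*\mathcal L_z\cong\mathcal L_z.$$
Moreover $\delta^*\mathcal L_z$ is constant, with $G^F$ acting by $z$.

Let $\sigma A$ denote $A$ with its coefficients twisted by $\sigma$. The functor $A\mapsto\sigma A\otimes\mathcal L_z$ is monoidal. There is an evident semilinear isomorphism $ch(A)\to ch(\sigma A\otimes\mathcal L_z)$. It commutes with rotations, and it intertwines $a\in L[G^F]$ with $\xi(a)$.

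Put $P_\xi=\Delta_{\gamma_\xi,\xi\lambda}$. For $A\in\mathcal D$ put
$$\xi A=P_\xi\star(\sigma A\otimes\mathcal L_z)\star P_\xi^{-1}.$$
By 1.5(b), this is transport of bimodules along $\gamma_\xi\otimes\sigma$. So it is an action of $\Gamma$ on $\mathcal D$ commuting with $F$.

The minimal object $F^*P_\xi\star(\sigma P\otimes\mathcal L_z)\star P_\xi^{-1}$ has the same length as $P$. Choose an isomorphism between them. Composing the semilinear isomorphism above with $j_{P_\xi}$, we get natural semilinear isomorphisms
$$u_\xi:\mathbf t_G(A)\to\mathbf t_G(\xi A).$$
For $H$ we define $u_\xi$ directly, by the automorphism $\gamma_\xi$ of $H$ and the action of $\sigma$ on coefficients.

**Lemma 3.2.** *The maps $u_\xi$ commute with rotations. We have $u_\xi u_{\xi'}=c(\xi,\xi')u_{\xi\xi'}$, where $c(\xi,\xi')\in L^\times$ is independent of $A$. For $H$ we have $c=1$.*

This is clear for $H$. For $G$, 2.1 shows that $u_\xi$ carries the rotation of $C$ to the rotation of $\xi C$, up to an isomorphism $\xi FC\cong F\xi C$ which is natural in $C$. By 1.5(c) this isomorphism is a scalar. Taking $C=1$, we see that the scalar is $1$.

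Next, $P_\xi\star(\sigma P_{\xi'}\otimes\mathcal L_z)$ is a shift of $P_{\xi\xi'}$. By 2.1, $u_\xi u_{\xi'}$ therefore differs from $u_{\xi\xi'}$ by $\mathbf t$ of a natural automorphism of $\xi\xi'A$. This is a scalar by 1.5(c). $\square$

**3.3.** The object $A_0$ is stable under $\Gamma$. By 3.2, conjugation by $u_\xi$ induces the same automorphism of $\mathcal T(A_0,A_0)$ for $G$ as for $H$. It takes the central idempotent of $\chi$ to that of $\xi\chi$, and similarly for $\psi$. Hence $\psi\mapsto\chi_\psi$ is equivariant.

Fix $\psi$, put $\chi=\chi_\psi$, and let $K\subset L$ be the fixed field of $\Gamma_\psi$. The simple factors of the degree zero part of $\mathcal T(A_0,A_0)$ are indexed by a character and a cohomological degree. We take $L$ large enough to split them. Choose a factor $\operatorname{End}_L(U)$ belonging to $\psi$. It is stable under $\Gamma_\psi$, because the Künneth projectors are algebraic [KM] and commute with $u_\xi$.

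This factor cuts out summands
$$U_\chi\otimes U\otimes M\subset\mathbf t_G(A_0),\qquad U_\psi\otimes U\otimes M'\subset\mathbf t_H(A_0).$$
Here $U_\chi$ and $U_\psi$ afford $\chi$ and $\psi$. By 2.3, $M$ and $M'$ are Chow motives of rank one over $L$, with endomorphism ring $L$.

For $\xi\in\Gamma_\psi$, the map $u_\xi$ is a tensor product of three semilinear maps. A semilinear automorphism of $M$ is determined up to a scalar by its effect on $L$. So the factor sets of $M$ and $M'$ are inflated from classes $b_\psi,b'_\psi\in\operatorname{Br}K$. By 3.2,
$$c=[\chi]+[U]+b_\psi,\qquad0=[\psi]+[U]+b'_\psi.\tag{a}$$

We have $[St]=0$, since $St$ is realized on the rational homology of the building, on which the $\gamma_\xi$ act. So 0.4(b) follows from (a) once we show:

(b) *$b_\psi-b'_\psi$ is the restriction to $K$ of $b_{St}-b'_{St}$.*

By the Hasse principle, it is enough to check (b) at each place $v$ of $K$.

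**3.4.** Regard $M$ as a motive with rational coefficients. The crossed product of $L/K$ with class $b_\psi$ acts on it, and has degree $[L:K]$.

Suppose that $v$ lies over a prime $\ell\ne p$. The $\mathbf Q_\ell$-cohomology of $M$ is free of rank one over $L\otimes\mathbf Q_\ell$ [KM]. Its $v$-part is a module of dimension $[L:K]$ over $K_v$, so $b_\psi$ splits at $v$. The same applies to $b'_\psi$.

Suppose that $v$ lies over $p$. Choose a finite field $F_{q_1}$ over which $M$, $M'$ and all their endomorphisms are defined. Their Frobenius endomorphisms are then elements $\varphi,\varphi'\in K$. By [KM], the $v$-part of the crystalline cohomology of $M$ has dimension $[L:K][K_v:\mathbf Q_p]$. It is an isocrystal of the single slope $v(\varphi)/v(q_1)$. By the Dieudonné–Manin theorem, the centralizer of $K_v$ in its endomorphism algebra is central simple of degree $[L:K]$. So this centralizer is our crossed product at $v$. Hence, with a sign depending only on conventions,
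$$\operatorname{inv}_v(b_\psi-b'_\psi)=\pm[K_v:\mathbf Q_p]\,v(\varphi/\varphi')/v(q_1).$$
The next lemma now gives 3.3(b) at all finite places.

**Lemma 3.5.** *For suitable $q_1$, the ratio $\varphi/\varphi'$ is independent of $\psi$.*

Choose $m$ so that $F^m$ is a split Frobenius map over $F_{q_1}$ on both $G$ and $H$, and so that $P$, the $B_t$ and the $\epsilon_t$ are defined over $F_{q_1}$. The functor $F^m$ on $\mathcal D$ fixes objects and multiplies morphisms of degree $n$ by $q_1^n$.

The Frobenius endomorphism of $\mathbf t(A)$ is pull-back by $F^m$, followed by the map given by the $F_{q_1}$-structure of $P\star A$. By 2.1(a), pull-back by $F$ is the rotation of $A$ followed by $j_P$. So pull-back by $F^m$ is the $m$-fold rotation of $A$ followed by $j_{P'}$, where
$$P'=(F^{m-1})^*P\star\cdots\star F^*P\star P.$$
The minimal object $P'$ is a shift of $1_\lambda$.

Thus Frobenius is the $m$-fold rotation of $A$, followed by $\mathbf t$ of an isomorphism $F^mA\to A$. This isomorphism commutes with morphisms of degree $n$ up to the factor $q_1^n$, because the generators in 1.5 are defined over $F_{q_1}$. By 1.5(c) it is a scalar independent of $A$. The same holds for $H$, and rotations correspond under 2.4(a). $\square$

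**3.6.** Suppose that $v$ is real. Choose $\xi=(z,\sigma)\in\Gamma_\psi$ such that $\sigma$ is a complex conjugation at $v$. Then $\xi^2=1$.

The module $U_\chi$ has a non-zero bilinear form with $(gx,gy)=z(g)(x,y)$. The module $U_\psi$ has one with $(hx,\gamma_\xi(h)y)=(x,y)$. Each form is unique up to a scalar, and is symmetric or alternating. Let $\varepsilon(\chi)$ and $\varepsilon(\psi)$ be the corresponding signs.

Comparison with an invariant hermitian form shows that these signs are the images of $[\chi]$ and $[\psi]$ in $H^2(\langle\xi\rangle,\mathbf C^\times)=\{\pm1\}$. By 3.3(a), the next lemma gives 3.3(b) at $v$. It therefore completes the proof of Theorem 0.4.

**Lemma 3.7.** *The product $\varepsilon(\chi_\psi)\varepsilon(\psi)$ is the same for all $\psi$ fixed by $\xi$.*

We work over $\bar{\mathbf Q}_\ell$. Poincaré duality pairs the cohomology of $ch(A)$ with that of $ch(\mathbb DA)$. This pairing is perfect, natural and graded symmetric. The functor $\mathbb D$ is monoidal. A rotation, being a pull-back, multiplies the pairing by a constant.

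For $A\in\mathcal D$ define
$$A^\natural=P_\xi\star(\mathbb DA\otimes\mathcal L_z)\star P_\xi^{-1}\ \text{ for }G,\qquad A^\natural=\gamma_{\xi*}\mathbb DA\ \text{ for }H.$$
Both are contravariant monoidal equivalences. Both act on $R$ by $\gamma_\xi$, and both take $B_t$ to $B_{\gamma_\xi(t)}\{1\}$. By 1.5(b) they agree, and $A^{\natural\natural}=A$.

The object $\mathbb DP$ is a shift of $\sigma P$. So, using $j_{P_\xi}$ as in 3.1, we get perfect pairings $(\,,)_A$ between $V(A)$ and $V(A^\natural)$. They are equivariant in the sense of 3.6, and they have the following properties.

(i) The adjoint of $\mathbf t(f)$ is $\mathbf t(f^\natural)$.

(ii) The adjoint of $\rho_{A,C}$ is $\rho^{-1}_{A^\natural,C^\natural}$.

(iii) $(y,x)_{A^\natural}=\eta(-1)^{\deg x}(x,y)_A$, with $\eta$ independent of $A$.

Property (i) is naturality. By 2.1, (ii) holds up to a natural automorphism of $C$. This is a scalar by 1.5(c), and it equals $1$, as one sees for $C=1$. For (iii), note that $P_\xi\star(\mathbb DP_\xi\otimes\mathcal L_z)$ is a shift of $1_\lambda$. So graded symmetry gives (iii) up to a natural automorphism of $A$, which is again a scalar. Applying (iii) twice gives $\eta=\pm1$.

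We thus have a non-degenerate form on $V(A_0\oplus A_0^\natural)$. By (i), (ii) and 2.4, its adjoint involution on $\mathcal T$ is the same for $G$ as for $H$. On the $\chi$-isotypic part, the form is the tensor product of the form on $U_\chi$ and a form on the multiplicity space. The sign $\tau$ of the latter is determined by the involution, so it is the same for $G$ and $H$.

If $\psi$ occurs in degree $i$, then $\chi$ occurs in degree $i+l(w_1)$. So (iii) gives
$$\varepsilon(\chi)\tau=\eta_G(-1)^{i+l(w_1)},\qquad\varepsilon(\psi)\tau=\eta_H(-1)^i.$$
Multiplying these two equations proves the lemma. $\square$

## 4. Adjoint groups and unitary groups

**4.1.** By 0.4(a) and [DL, 10.7], $\chi_{St}$ is the constituent of the Gelfand–Graev character that lies in $\mathcal E_\lambda$. It occurs there once. Let $\omega$ be its character on $Z^F$, where $Z$ is the centre of $G$. Assume that $G$ is not a torus.

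Let $a$ generate $F_p^\times$. Choose $t\in T^F$ on which all simple roots take the value $a$. Then $t^{p-1}\in Z^F$. Let $\vartheta$ be a non-degenerate character of $B_u^F$, where $B_u$ is the unipotent radical of $B$.

The character of $B_u^FZ^F\langle t\rangle$ induced by $\vartheta\omega$ is irreducible and stable under $\Gamma$. It occurs once in the restriction of $\chi_{St}$. So *$[\chi_{St}]$ is the class of this character of degree $p-1$.*

For $\mathcal Z=1$, this is the class of the cyclic algebra of $K(\zeta_p)/K$ with parameter $\omega(t^{p-1})^{\pm1}$, where $K=\mathbf Q(\chi_{St})$; compare [Oh1]. It is zero if $Z=1$.

**4.2.** In the rest of this section, $\mathcal Z=1$ and $F$ is a Frobenius map over $F_q$. Let $O$ be an $F$-orbit consisting of $d$ simple factors of $H_{ad}$. It gives a group over $F_{q^d}$, and a factor $\psi_O$ of $\psi$. Put $\epsilon=1$ if this group is split, and $\epsilon=-1$ if it is twisted by an automorphism of order $2$.

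Let $\Gamma_O\subset\Gamma$ be the stabilizer of $(O,\psi_O)$, and let $k_O$ be its fixed field. Define $b_O\in\operatorname{Br}k_O$ from $\psi_O$ as in 0.3. The matrix algebra of $\psi$ is the tensor product of those of the $\psi_O$. So, with $K=\mathbf Q(\chi_\psi)$,
$$[\psi]=\sum_O\operatorname{Cor}_{Kk_O/K}(b_O\otimes Kk_O),\tag{a}$$
where $O$ runs over representatives of the $\Gamma_\psi$-orbits.

Call $\psi_O$ *odd* in the following three cases:

- it has type $A$ or ${}^2A$, and its partition has a $2$-core of size $r\equiv2,3\pmod4$;
- it is one of the characters $\phi_{64,4},\phi_{64,13}$ of $E_6$;
- it lies in the Harish-Chandra series of ${}^2E_6$ attached to the cuspidal unipotent character of ${}^2A_5$.

We use two known results.

(b) The Brauer class of $\psi_O$ is $\mathfrak q$ if $\psi_O$ is odd and $\epsilon=-1$. It is also $\mathfrak q$ if $\psi_O$ lies in the series of a cuspidal unipotent character of $E_7$, and then $\mathbf Q(\psi_O)=\mathbf Q(\sqrt{-q})$. In all other cases it is zero. (See [L2], [G], [GM, §4.5].)

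(c) Let $d=1$, and let $O$ have type $D$ or $E_6$. If $\psi_O$ is fixed by a graph automorphism commuting with $F$, then it has an extension by this automorphism with the same character field. The exception is that, for odd $\psi_O$, the field is $\mathbf Q(\sqrt{\epsilon q})$. (See [DuM] and [RSST, 7.4].)

The group $\Gamma_O$ maps to the group $\Omega$ of diagram automorphisms of $O$ commuting with $F$. Let $f\in\Omega$ be induced by $F$. In types $A_{m-1}$ $(m\ge3)$ and $E_6$, we define a character $\kappa$ of $\Omega$, and hence of $\Gamma_O$.

- If $\epsilon=1$, then $\Omega=\langle f\rangle\times\langle g\rangle$, where $g$ is the graph automorphism. We put $\kappa(f)=1$ and $\kappa(g)=-1$.
- If $\epsilon=-1$, then $\Omega=\langle f\rangle$ has order $2d$. We let $\kappa$ be a faithful character.

We write $(\kappa,a)$ for the class of the cyclic algebra over $k_O$ defined by $\kappa$ and $a$.

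**Proposition 4.3.** *Assume that $O$ has type $A$, or that $d=1$. If $\psi_O$ is not odd, then $b_O$ is the Brauer class of $\psi_O$. If $\psi_O$ is odd, then*
$$b_O=(\kappa,q^d)\ \text{ for }\epsilon=1,\qquad b_O=\mathfrak q+(\kappa,-q^d)\ \text{ for }\epsilon=-1.$$
*In all cases $2b_O=0$.*

We use the following standard fact. Suppose that a product of cyclic groups, of orders $n_i$, acts on a central simple algebra through commuting elements $y_i$ with $y_i^{n_i}=a_i$. Then twisting the algebra by a homomorphism $(\kappa_i)$ from the Galois group changes its class by $\pm\sum(\kappa_i,a_i)$.

Outside type $A$, the image of $\Gamma_O$ in $\Omega$ is cyclic, and the result follows from 4.2(b),(c).

In type $A_{m-1}$ with $\epsilon=1$, consider the permutation module on rational flags. The operators $f$ and $gT_{w_0}$ commute with each other and with the Hecke algebra. So they act through elements $y_1,y_2$ of the simple algebra of $\psi_O$. We have $y_1^d=1$ and $y_2^2=T_{w_0}^2=q^{dk}$, where $k$ is $\binom m2$ plus the sum of the contents of the partition. Removing dominoes shows that $k\equiv\lfloor r/2\rfloor\pmod2$. This gives the result.

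In type $A$ with $\epsilon=-1$, the character $\psi_O$ occurs once in an intersection cohomology group $\mathbf H^j$ of the closure of a Deligne–Lusztig variety, and $j\equiv\lfloor r/2\rfloor\pmod 2$. (See [L2, 1.2, 1.3, 1.13] and 4.2(b).) The split Frobenius map over $F_q$ acts on this variety and induces $f^{\pm1}$ on the group. Let $y$ be its action on the $\psi_O$-part of $\mathbf H^j$.

By the known Frobenius eigenvalues of unitary groups, $y^{2d}=(-q^d)^j$ (see [L1, Ch. 11], [DuM]). For each group element $h$, the trace of $hy$ is rational, by Gabber's theorem [Fu]. So $y$ lies in the simple algebra of $\psi_O$. This gives the result, since $2(\kappa,-q^d)=(\kappa,q^{2d})=0$. $\square$

**Corollary 4.4.** *(a) If $G$ is simple and adjoint, the Brauer class of $\chi_\psi$ is given by 4.2(a) and 4.3. Its order is at most $2$.*

*(b) Let $G^F=U_n(q)$ and $\chi=\chi_\psi$. Let $j$ be the number of unitary factors of $H^F$ on which $\psi$ is odd. Then $[\chi]=j\mathfrak q+[\chi_{St}]$. If $\chi$ is real-valued, its Frobenius–Schur indicator is $(-1)^j\omega(z_0)^{n-1}$, where $z_0$ generates the centre of $G^F$.*

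In (a), $[\chi_{St}]=0$. A factor of $H$ which is not of type $A$ is stable under $F$ and $\Gamma$. Indeed, in exceptional types there is at most one such factor. In classical types, these factors belong to the eigenvalues $1$ and $-1$ of the semisimple element in the natural representation of the simply connected dual group. So 4.3 applies to every $O$.

In (b), an element of $W=S_n$ never induces a graph automorphism on a factor of $H$. If $\epsilon=1$, then $d$ is even, so $(\kappa,q^d)=0$. If $\epsilon=-1$, then $d$ is odd and $\kappa^d=1$, so $(\kappa,-q^d)=(\kappa,(-q)^d)=0$. This gives the formula for $[\chi]$.

In 4.1 we can take $t^{p-1}=1$ if $n$ is odd, and $t^{p-1}$ a generator of the centre if $n$ is even and $p\ne2$. If $p=2$, a real-valued $\chi$ has $\omega=1$. The formula for the indicator follows. $\square$

**4.5.** Now let $G$ be as in 0.2. Identify $\lambda$ with an element $s$ in a maximal torus of the simply connected dual group $G^*$. The action of $\Gamma$ on $H$ factors through a subgroup of $(\mathbf Z/N)^\times$, and we replace $\Gamma$ by this subgroup. Since $G$ is split, $q\in\Gamma$, and $q$ acts on $O$ as $f^{\pm1}$.

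Assume that $\psi_O$ is odd. Let $\Psi$ be one of the corresponding components of the system of roots of $G^*$ that are trivial on $s$. Its type is $E_6$, or $A_{m-1}$ with $m=3$ or $m\ge5$.

Let $\Gamma_\Psi\subset\Gamma_O$ be the stabilizer of $\Psi$. The quotient $\Gamma_O/\Gamma_\Psi$ is cyclic of order $d$, generated by $q$. On $\Gamma_\Psi$, the character $\kappa$ is $1$ or $-1$ according as the action on the diagram of $\Psi$ is trivial or not. We have $\kappa(q^d)=\epsilon$.

**Lemma 4.6.** *If $\kappa\ne1$, there is a multiset $S$ of $N$-th roots of unity such that*

*(a) $1\notin S$, the cardinality of $S$ is odd, and the product of its elements is $1$;*

*(b) $S^\sigma=S^{\kappa(\sigma)}$ for all $\sigma\in\Gamma_\Psi$.*

Let $\sigma\in\Gamma_\Psi$. If $\kappa(\sigma)=1$, put $\hat\gamma=\gamma_\sigma$. Otherwise put $\hat\gamma=-w_{0,\Psi}\gamma_\sigma$. In both cases $\hat\gamma$ fixes $\Psi$ pointwise, and $\mu(s)^\sigma=(\hat\gamma\mu)(s)^{\kappa(\sigma)}$ for every weight $\mu$.

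Call a root *adjacent* if it is neither in $\Psi$ nor orthogonal to $\Psi$. An adjacent root is non-trivial on $s$. So it is enough to find one of the following.

(I) An odd number of adjacent roots, permuted by every $\hat\gamma$, whose sum lies in $\mathbf Z\Psi$. We then let $S$ consist of their values at $s$.

(II) A weight $\mu$, fixed by every $\hat\gamma$, such that $2\mu$ is congruent modulo $\mathbf Z\Psi$ to an adjacent root. Then $\zeta=\mu(s)\ne\pm1$, and we take $S=\{\zeta,\zeta,\zeta^{-2}\}$.

If $G^*$ has type $A$, or if $G^*$ has type $E_6$ and $\Psi$ has type $A_5$ or $E_6$, then $W$ does not induce the graph automorphism of $\Psi$. So $\kappa=1$ in these cases.

In types $B,C,D$, write $\Psi=\{e_i-e_j\}$ and use (II) with $\mu=e_1$. In type $G_2$, use (II) with the short root restricting to $\omega_1$. In type $F_4$, use (I) with the three roots that have the length of the roots of $\Psi=A_2$ and restrict to $\omega_1$.

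Let $G^*$ have type $E_n$, with Coxeter number $h$, and let $\Psi=A_{m-1}$ with $m$ odd. Fix a subsystem $A_2\subset\Psi$. Exactly $h-3$ roots restrict to its weight $\omega_1$. Their sum is $(h-3)\omega_1$, because $A_2+A_2^\perp$ has full rank. This sum lies in $\mathbf Z\Psi$, since $3\mid h$. Of these roots, $m-3$ lie in $\Psi$. The other $h-m$ satisfy (I).

The remaining cases are read off from the standard branching rules. In the table, roots and weights are specified by their restrictions to $\Psi$.

| $G^*$ | $\Psi$ | $\Psi^\perp$ | choice |
|---|---|---|---|
| $E_7$ | $A_5$ | $A_2$ | (I): the three roots over $\omega_2$ |
| $E_7$ | $A_5$ | $A_1$ | (II): the weight of the $56$-dimensional module over $\omega_2$ |
| $E_7$ | $A_7$ | $\emptyset$ | (II): the weight of that module over $\omega_2$ |
| $E_7$ | $E_6$ | $\emptyset$ | (II): the weight of that module over $\omega_1$ |
| $E_8$ | $A_5$ | $A_2+A_1$ | (I): the three roots over $\omega_2$ |
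| $E_8$ | $A_7$ | $A_1$ | (I): the two roots over $\omega_2$ and the root over $\omega_4$ |
| $E_8$ | $A_7$ | $\emptyset$ | (II): the root over $\omega_3$ |
| $E_8$ | $E_6$ | $A_2$ | (I): the three roots over $\omega_1$ |

This covers all cases. $\square$

For $u\in(\mathbf Z/N)^\times$ and a prime $\ell$, let $u_\ell$ be the element which agrees with $u$ on the $\ell$-part of $N$ and with $1$ on the rest.

**Lemma 4.7.** *Let $S$ satisfy 4.6(a). Assume that $S^u=S$, and let $\tau=u_\ell^e$ with $e\in\mathbf Z$. Then $S^\tau\ne S^{-1}$. In particular, $S\ne S^{-1}$.*

Suppose that $S^\tau=S^{-1}$. After replacing $u$ by an odd power, we may assume that $\langle u,-\tau\rangle$ is a $2$-group. This group preserves $S$.

A fixed point is fixed by $u$, hence by $\tau$, and it is also fixed by $-\tau$. So it equals $-1$. Since $|S|$ is odd, $-1$ has odd multiplicity in $S$.

The group contains an element which inverts all roots of unity of $2$-power order. This element is $-\tau$ if $\ell\ne2$, and $-\tau u^{-e}$ if $\ell=2$. So on any orbit of size $>1$, the $2$-primary parts either cancel in pairs, or are all equal to one sign. As the size is even, their product is $1$ in both cases.

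Hence the product of the elements of $S$ has $2$-primary part $-1$. This contradicts 4.6(a). $\square$

**4.8.** We prove Theorem 0.2. By 4.4(a), 4.3 and 4.2(b), it is enough to show that $b_O=0$ when $\psi_O$ is odd. If $\kappa=1$, then $\epsilon=1$ and this is clear. Otherwise choose $S$ as in 4.6, and put $u=\epsilon q^d$. Then $S^u=S$.

Let $v$ be a place of $k_O$, of local degree $e$. The invariant of $(\kappa,u)$ at $v$ is the value of $\kappa$ on the local Artin symbol of $u$.

*Let $v$ lie over $\ell\ne p$.* Up to inversion, the symbol is
$$\tau=u_\ell^e=\epsilon_\ell^e\,(q_\ell^e)^d.$$
The elements $\epsilon_\ell^e$ and $q_\ell^e$ are themselves symbols, so they lie in $\Gamma_O$. The $d$-th power of $q_\ell^e$ lies in $\Gamma_\Psi$. So does $\epsilon_\ell^e$: if $\epsilon=-1$, the involution of the cyclic group $\Omega$ stabilizes $\Psi$. Hence $\tau\in\Gamma_\Psi$. By 4.6(b) and 4.7, $\kappa(\tau)=1$.

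*Let $v$ lie over $p$.* The symbol is $q^{de}$, up to inversion, and $\kappa(q^{de})=\epsilon^e$. The invariant of $\mathfrak q$ at $v$ is $e/2$. So $b_O$ splits at $v$.

*Let $v$ be real.* If $\epsilon=1$, then $u>0$ and $b_O$ splits at $v$. If $\epsilon=-1$, the symbol is $-1\in\Gamma_O$. As above, it lies in $\Gamma_\Psi$. Since $S\ne S^{-1}$, we have $\kappa(-1)=-1$. This cancels the invariant of $\mathfrak q$.

Thus $b_O=0$, and 0.2(b) follows. The exceptional characters in 0.2(b) are not rational, so 0.2(a) follows as well. $\square$

## 5. A bound for Schur indices

**5.1.** We prove Theorem 0.5 for a simple group $G'$ and a character $\chi'\in\operatorname{Irr}(G'^F)$. Choose a regular embedding with $G_{der}=G'$, taking $G=G'$ if $G'$ is adjoint. Let $\chi=\chi_\psi$ lie over $\chi'$.

Let $\iota$ be the pinned automorphism of $G$ which acts on $X(T)$ by $-w_0$. It commutes with $F$. Put $\chi^\dagger=\bar\chi\circ\iota$. (The action of $\iota$ on characters is studied in [AM]. The use of anti-automorphisms to bound Schur indices is classical, see [Go].)

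Each Deligne–Lusztig character is fixed by $\dagger$. So $\chi^\dagger=\chi_{\psi^\dagger}$, where $\psi^\dagger$ has the same multiplicities as $\psi$ in all the $R_w$.

Suppose that $\psi^\dagger=\psi$. Then $\chi'^\dagger$ is conjugate to $\chi'$ under $G^F$. So some anti-automorphism of $G'^F$ fixes $\chi'$. It induces an anti-automorphism of the simple algebra of $\chi'$ which is trivial on the centre. Hence the Brauer class of $\chi'$ has order at most $2$. The same argument applies to $\chi$ itself. In particular, it applies whenever $\psi=St$.

**5.2.** Suppose that $\psi^\dagger\ne\psi$. A unipotent character is determined by its multiplicities in the $R_w$, unless the group has a factor of type $G_2,F_4,E_6,E_7,E_8$ or ${}^2B_2$. In types $E_6$ and ${}^2E_6$, the only ambiguity is between the two cuspidal characters with field $\mathbf Q(\zeta_3)$. (See [DM, 6.3] and [GM, §4.5].)

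If $H=G$, then $\chi'$ is unipotent, and the bound is known [G]. If $G'$ is adjoint and $F$ is a Frobenius map, the bound is 4.4(a). If $G'^F$ is a Ree group of type $F_4$ and $H\ne G$, then $H_{ad}^F$ is a Suzuki group on which $\Gamma$ acts trivially. By 0.4 and 4.1, $[\chi]$ then comes from the Brauer class of a unipotent character, and the bound again follows.

There remains the case where $G'$ is simply connected of type $E_7$, $H_{ad}$ has type $E_6$, and $\psi$ is cuspidal with field $\mathbf Q(\zeta_3)$.

**5.3.** In this case $\Gamma$ acts on $H_{ad}$ through a group of order at most $2$. So, whenever $\Gamma$ acts faithfully on $L$, we have $2[\psi]=0$, by 4.2(b) and the twisting formula in 4.3. We also have $2[\chi_{St}]=0$, by 5.1. Hence $2[\chi]=0$ by 0.4.

With $\mathcal Z=1$, this shows that $\chi$ has Schur index at most $2$. Now take $\mathcal Z=\operatorname{Irr}(G^F/G'^F)$. If $\Gamma\cap\mathcal Z=1$, then $[\chi]$ is the Brauer class of $\chi'$, and we are done.

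Otherwise, the semisimple element of the adjoint dual group has a disconnected centralizer of type $E_6$. It lies in the one-dimensional centre of a Levi subgroup and is fixed by inversion, so it is an involution. After multiplying $\chi$ by a linear character, we may assume that $\lambda$ has $2$-power order.

By the equivariance in 0.4, $\mathbf Q(\chi)$ lies in a field $\mathbf Q(\zeta_{2^k},\zeta_3)$, whose degree is a power of $2$. The restriction of $\chi$ to $G'^F$ is multiplicity free [GM, §1.7]. So the Schur index $m$ of $\chi'$ is a power of $2$.

Let $\tau\in\operatorname{Gal}(\bar{\mathbf Q}/\mathbf Q)$ fix all roots of unity of $2$-power order and invert $\zeta_3$. Then $\chi^\tau=\chi^\dagger$. So $\chi'^\tau$ is conjugate to $\chi'^\dagger$ under $G^F$. Hence the simple algebra of $\chi'$ has an anti-automorphism which acts on its centre by $\tau$. Its local invariants therefore satisfy $\operatorname{inv}_{\tau v}=-\operatorname{inv}_v$.

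By the theorem of Benard and Schacher [BS], $\operatorname{inv}_{\tau v}=\operatorname{inv}_v$ for every $\tau$ that fixes $\zeta_m$. So $2\operatorname{inv}_v=0$ for all $v$, and $m\le2$. This completes the proof of Theorem 0.5. $\square$

## References

[AM] P. Arote and M. Mishra, *Prasad's conjecture about dualizing involutions*, arXiv:2211.11395.

[BS] M. Benard and M. Schacher, *The Schur subgroup II*, J. Algebra 22 (1972).

[Bo] M. Bondarko, *Weight structures vs. t-structures*, J. K-Theory 6 (2010); *$\mathbf Z[1/p]$-motivic resolution of singularities*, Compos. Math. 147 (2011).

[CD] D.-C. Cisinski and F. Déglise, *Triangulated categories of mixed motives*, Springer, 2019.

[DL] P. Deligne and G. Lusztig, *Representations of reductive groups over finite fields*, Ann. Math. 103 (1976).

[DM] F. Digne and J. Michel, *On Lusztig's parametrization of characters of finite groups of Lie type*, Astérisque 181–182 (1990).

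[DuM] O. Dudas and G. Malle, *Rationality of extended unipotent characters*, 2024.

[EW] B. Elias and G. Williamson, *Soergel calculus*, Represent. Theory 20 (2016).

[E] A. Eteve, *Free monodromic Hecke categories and their categorical traces*, arXiv:2412.13323; *Jordan decomposition, categorical traces and Deligne–Lusztig theory*, arXiv:2501.04113.

[Fu] K. Fujiwara, *Independence of $\ell$ for intersection cohomology (after Gabber)*, Adv. Stud. Pure Math. 36 (2002).

[G] M. Geck, *Character values, Schur indices and character sheaves*, Represent. Theory 7 (2003); see also arXiv:math/0306267 and math/0306268.

[GM] M. Geck and G. Malle, *The character theory of finite groups of Lie type*, Cambridge Univ. Press, 2020.

[Go] R. Gow, *On the Schur indices of characters of finite classical groups*, J. London Math. Soc. 24 (1981).

[JY] F. Jin and E. Yang, *Künneth formulas for motives and additivity of traces*, Adv. Math. 376 (2021).

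[KM] N. Katz and W. Messing, *Some consequences of the Riemann hypothesis for varieties over finite fields*, Invent. Math. 23 (1974).

[L1] G. Lusztig, *Characters of reductive groups over a finite field*, Ann. Math. Studies 107, 1984.

[L2] G. Lusztig, *Rationality properties of unipotent representations*, J. Algebra 258 (2002). Numbering as in the arXiv version of March 2001.

[LY] G. Lusztig and Z. Yun, *Endoscopy for Hecke categories, character sheaves and representations*, Forum Math. Pi 8 (2020); revised version, arXiv:1904.01176.

[Oh1] Z. Ohmori, *On the Schur indices of certain irreducible characters of reductive groups over finite fields*, Osaka J. Math. 25 (1988).

[Oh2] Z. Ohmori, *On a Zelevinsky theorem and the Schur indices of the finite unitary groups*, J. Math. Sci. Univ. Tokyo 4 (1997).

[RS] T. Richarz and J. Scholbach, *The intersection motive of the moduli stack of shtukas*, Forum Math. Sigma 8 (2020).

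[RSST] L. Ruhstorfer, A. A. Schaeffer Fry, B. Späth and J. Taylor, *Towards the inductive McKay–Navarro condition for groups of Lie type*, arXiv:2506.17123.

[SV] B. Srinivasan and C. R. Vinroot, *Galois group action and Jordan decomposition of characters of finite reductive groups with connected center*, arXiv:1808.07116.

[SW] W. Soergel and M. Wendt, *Perverse motives and graded derived category $\mathcal O$*, J. Inst. Math. Jussieu 17 (2018).

[TV] S. Trefethen and C. R. Vinroot, *A computational approach to the Frobenius–Schur indicators of finite exceptional groups*, arXiv:1905.09379.

[T1] A. Turull, *The Schur index of projective characters of symmetric and alternating groups*, Ann. Math. 135 (1992).

[T2] A. Turull, *The Schur indices of the irreducible characters of the special linear groups*, J. Algebra 235 (2001).

[T3] A. Turull, *Schur indices of perfect groups*, Proc. Amer. Math. Soc. 130 (2002).

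[V] C. R. Vinroot, *Duality, central characters, and real-valued characters of finite groups of Lie type*, Osaka J. Math. 47 (2010).

[Z] A. Zelevinsky, *Representations of finite classical groups*, Lecture Notes in Math. 869, 1981.
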